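\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{{\mathbb S^2}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the turning points of the Gelfand problem in three-dimensional star-shaped domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the solution branch of the Gelfand problem
\[
-\Delta u=\la e^u\ \hbox{ in }\Om,\qquad u=0\ \hbox{ on }\pa\Om,
\]
has infinitely many turning points in every smooth bounded strictly star-shaped domain of $\R^3$, and so in every smooth bounded convex one. No symmetry, genericity or nondegeneracy is assumed. More generally, $\la$ is not eventually monotone along any curve of solutions that blows up.
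\end{abstract}

\section{Main results and Background}

Consider the classical solutions of
\begin{equation}\label{G}
-\Delta u=\la e^u\ \hbox{ in }\Om,\qquad u=0\ \hbox{ on }\pa\Om,\qquad \la>0 .
\end{equation}
Throughout, $\Om\subset\R^3$ is a smooth bounded domain which is strictly star-shaped, that is, $x\cdot\nu>0$ on $\pa\Om$. In a ball, the curve of solutions reverses its direction infinitely often. Our purpose is to show that this happens in every such $\Om$. We give the statements now and discuss the earlier work afterwards.

By a \emph{curve of solutions} we mean a continuous map $s\mapsto(\la(s),u(s))\in\R\times C^2(\overline\Om)$, $s>0$, whose values solve \eqref{G} and which is $C^1$ near each point after a homeomorphic change of parameter.

\begin{theorem}\label{th1}
Let $(\la(s),u(s))$ be a curve of solutions with $\|u(s)\|_{L^\infty}\to\infty$ as $s\to\infty$. Then $\la$ is not monotone, even weakly, on any interval $(s_0,\infty)$.
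\end{theorem}

Analytic bifurcation theory provides a distinguished curve, which we call the \emph{principal branch} (see \cite[Chapter 9]{BT} and \cite{D00,D08,FZ}). It leaves $(0,0)$ along the minimal solutions, it has a real-analytic reparametrization near each point, and $\|u(s)\|_{L^\infty}\to\infty$. A \emph{turning point} is a strict local extremum of $\la(s)$.

\begin{theorem}\label{th2}
The principal branch of \eqref{G} has infinitely many turning points.
\end{theorem}

\begin{remark}
The curve may cross other branches and may blow up at several points. Its singular limits may be degenerate to any order and need not be isolated. All these cases are covered.
\end{remark}

\begin{remark}
We do not claim that infinitely many solutions share one value of $\la$. The dimensions $4\le N\le 9$ are not treated, because Lemma \ref{homog} is specific to $\R^3$.
\end{remark}

We turn to the background. Problem \eqref{G} arises in thermal ignition and in the theory of isothermal gas spheres, in both cases in dimension three. Gelfand \cite{Ge} described the oscillating curve of solutions in the ball of $\R^3$. Joseph and Lundgren \cite{JL} showed that in the ball of $\R^N$ the oscillation occurs exactly for $3\le N\le9$. Dancer \cite{D00} obtained infinitely many turning points for certain symmetric domains close to a ball. Singular solutions in domains close to a ball were constructed by R\'eba\"{\i} \cite{Re} and by D\'avila and Dupaigne \cite{DD}.

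For general domains the known approach uses the Morse index. Dancer \cite{D08} proved that $-\Delta u=e^u$ has no negative solution of finite Morse index in $\R^3$, and Dancer and Farina \cite{DF} treated $3\le N\le9$. Figalli and Zhang \cite{FZ} obtained bounds in terms of the index for general supercritical nonlinearities in convex domains. It follows from these works that the index changes infinitely often along the branch. So the branch contains infinitely many points, each of which is \emph{either} a turning point \emph{or} a point of secondary bifurcation. For generic domains the second possibility can be removed by transversality arguments of the type in \cite{ST}. For a given domain the index cannot separate the two, and as far as we know the existence of infinitely many turning points was open, even for convex domains.

Our proof does not use the Morse index. Put
\begin{equation}\label{Sp}
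\mu=\log\la,\quad v=u+\mu,\quad S(v)=\int_\Om\Big(e^v-\frac12|\nabla v|^2\Big),\quad p(v)=\int_\Om e^v .
\end{equation}
Along any curve of solutions, $dS=p\,d\mu$. We show that the data $(\mu,S,p)$ of large solutions lie in a subanalytic set such that $dS-p\,d\mu$ has a strict sign on its subanalytic arcs that approach a singular solution. The sign comes from the complex indicial roots of the singular solution. We then prove that these two facts are incompatible when $\mu$ is monotone.

The blow-up analysis follows the scheme of a monotonicity formula combined with a classification of homogeneous solutions, as in \cite{Pa,DDWW}. For the exponential nonlinearity, partial regularity and blow-up of stationary solutions are studied in \cite{DL,DH,FWWW}; we prove what we need directly. The use of an analytic finite-dimensional reduction goes back to Simon \cite{Si}. The use of curve selection to find monotone quantities along a non-subanalytic curve is in the spirit of \cite{KMP}.

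Section 2 contains the monotonicity formula and the radial solutions. In Section 3 we show that almost homogeneous solutions are almost radial. Section 4 gives the energy estimates and the blow-up analysis. In Section 5 we expand the energy near a singular solution. Section 6 contains a lemma on subanalytic sets, and Section 7 the proofs of Theorems \ref{th1} and \ref{th2}.

\section{Monotonicity formula}

\subsection{The formula and core points}

Let $v$ be a smooth solution of
\begin{equation}\label{L}
-\Delta v=e^v
\end{equation}
in $\overline{B_r(y)}\subset\R^3$. Define
\[
D(y,r)=\frac1r\int_{B_r(y)}|\nabla v|^2,\quad m(y,r)=\frac1r\int_{B_r(y)}e^v,\quad h(y,r)=\fint_{\pa B_r(y)}v+2\log r,
\]
\[
E(y,r)=\tfrac12D(y,r)-m(y,r)+8\pi h(y,r).
\]
These quantities are invariant under the scaling $v\mapsto v(y+\rho\,\cdot)+2\log\rho$. With $t=\log r$ and $w(t,\theta)=v(y+e^t\theta)+2t$, we have
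\begin{equation}\label{cyl}
w_{tt}+w_t+\Delta_\theta w+e^w=2,\qquad h=\fint_\Sp w,\qquad h_t=2-\frac m{4\pi}.
\end{equation}
The monotonicity of $E$ is known, see \cite{DH,FWWW}. We need it in the following form.

\begin{lemma}\label{mono}
We have
\begin{gather}
E=\int_\Sp\Big(\frac12|\nabla_\theta w|^2-\frac12w_t^2-e^w+2+2w\Big),\qquad \frac{dE}{dt}=\int_\Sp w_t^2,\label{E}\\
\int_\Sp\Big[\Big(\frac12|\nabla_\theta w|^2-\frac12(w_t-2)^2-e^w\Big)\theta-(w_t-2)\nabla_\theta w\Big]=0.\label{force}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{L},
\begin{equation}\label{stress}
\operatorname{div}\Big[\Big(\frac12|\nabla v|^2-e^v\Big)I-\nabla v\otimes\nabla v\Big]=0 .
\end{equation}
Integrating over $B_r(y)$ gives \eqref{force}. Multiplying by $x-y$ and integrating gives
\[
\tfrac12D-3m=\int_\Sp\Big(\frac12|\nabla_\theta w|^2-\frac12(w_t-2)^2-e^w\Big).
\]
Add $2m=-2\int_\Sp(w_t-2)$ and $8\pi h=2\int_\Sp w$ to obtain the expression for $E$. Its derivative follows from \eqref{cyl}.
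\end{proof}

Put $\ve(y)=e^{-v(y)/2}$. We call $y$ a \emph{core point} if $v$ is a solution in $\overline{B_{\ve(y)}(y)}$ and $v\le v(y)+\log4$ there. Part (2) below is the usual doubling argument, cf.\ \cite{PQS}.

\begin{lemma}\label{core}
\begin{itemize}
\item[(1)] If $y$ is a core point, then $h(y,\ve(y))\ge-1$, and $E(y,r)\ge-11\pi$ for all $r\ge\ve(y)$ for which it is defined.
\item[(2)] If $v$ is a solution in $\overline{B_r(x)}$ and $re^{v(x)/2}\ge2$, then $B_r(x)$ contains a core point $y$ with $\ve(y)\le r/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) For $r\le\ve=\ve(y)$ we have $m(y,r)\le\frac{16\pi}3(r/\ve)^2$. By \eqref{cyl}, $h(y,\ve)\ge-\frac23$, and so $E(y,\ve)\ge-\frac{32\pi}3$. Now use the monotonicity.

(2) Let $y$ maximize $(r-|y-x|)e^{v(y)/2}$. Then $r-|y-x|\ge2\ve(y)$. For $z\in B_{\ve(y)}(y)$ we get $r-|z-x|\ge\frac12(r-|y-x|)$, and hence $e^{v(z)/2}\le2e^{v(y)/2}$.
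\end{proof}

\subsection{The radial solutions}

Let $V(x)=\log(2/|x|^2)$ and $L_0=\Delta+e^V$. If $Y_\ell$ is a spherical harmonic of degree $\ell$, then $L_0(r^\beta Y_\ell)=0$ if and only if $\beta^2+\beta+2=\ell(\ell+1)$. The roots are
\begin{equation}\label{roots}
\begin{aligned}
&\gamma=-\tfrac12+\tfrac{\sqrt7}2i\ \hbox{ and }\ \bar\gamma\quad(\ell=0),\qquad 0\ \hbox{ and }-1\quad(\ell=1),\\
&\gamma_\ell^+>\tfrac32\ \hbox{ and }\ \gamma_\ell^-<-\tfrac52\quad(\ell\ge2).
\end{aligned}
\end{equation}
Let $U$ be the radial entire solution of \eqref{L} with $U(0)=0$, and set
\[
U_\ve(x)=U(x/\ve)-2\log\ve,\qquad \varphi_\ve=U_\ve-V .
\]
As a function of $t=\log r$, $\varphi_\ve$ solves
\begin{equation}\label{ode}
\varphi_{tt}+\varphi_t+2(e^\varphi-1)=0 .
\end{equation}
It tends to $0$ as $t\to\infty$, see \cite{JL}. The origin is a hyperbolic focus of \eqref{ode}, so $\varphi_1=\re(Ar^\gamma)+O(r^{-1})$ at infinity for some $A\in\C\setminus\{0\}$. Near $r=0$ we have $\varphi_1=2\log r+O(1)$. Put $\zeta=A\ve^{-\gamma}$, so that $|\zeta|^2=|A|^2\ve$. Then, for all $r>0$,
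\begin{equation}\label{prof}
\begin{aligned}
&|\varphi_\ve|+|e^{\varphi_\ve}-1|\le C|\zeta|r^{-1/2},\\
&|\varphi_\ve-\re(\zeta r^\gamma)|+|e^{\varphi_\ve}-1-\re(\zeta r^\gamma)|\le C|\zeta|^2r^{-1}.
\end{aligned}
\end{equation}
The same bounds hold after applying $(r\pa_r)^j$, $j\le3$, to these four functions.

\section{Almost homogeneous solutions are almost radial}

\begin{lemma}\label{homog}
Let $v_k$ solve \eqref{L} in $\overline{B_{e^3}(0)}$. Suppose that $E_k(0,1)$ is bounded, that $h_k(0,1)$ is bounded below, and that $E_k(0,e^3)-E_k(0,e^{-3})\to0$. Then $w_k\to\log2$ in $C^2([-1,1]\times\Sp)$.
\end{lemma}

\begin{proof}
By \eqref{E}, $\pa_tw_k\to0$ in $L^2((-3,3)\times\Sp)$. In particular the oscillation of $h_k$ tends to $0$. By \eqref{cyl}, $\fint_\Sp e^{w_k}=2-\pa_th_k-\pa_t^2h_k$ tends to $2$ in distributions, hence as measures on $(-3,3)$. Jensen's inequality then shows that $h_k$ is bounded. Now \eqref{E} gives
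\begin{equation}\label{slab}
\limsup_{k\to\infty}\int_I\int_\Sp|\nabla w_k|^2\le C|I|\quad\hbox{for each compact interval }I\subset(-3,3).
\end{equation}
So a subsequence converges in $L^2_{loc}$ to a function $w=w(\theta)$, and $e^w\in L^1(\Sp)$ by Fatou's lemma. Put $v(r\theta)=w(\theta)-2\log r$.

Fix $z$ with $e^{-2}\le|z|\le e^2$ and a small $\rho$. By \eqref{slab}, $D_k(y,\rho)\le C$ for $y\in B_\rho(z)$ and large $k$, with $C$ independent of $\rho$. Since $v_k$ is superharmonic, its mean on a sphere is at most its mean on the ball. Passing to the limit and using Jensen's inequality,
\[
\limsup_{k\to\infty}\sup_{y\in B_\rho(z)}h_k(y,\rho)\le\log\Big(\frac C\rho\int_{B_{2\rho}(z)}e^v\Big).
\]
The right side tends to $-\infty$ as $\rho\to0$, because $e^v=r^{-2}e^{w(\theta)}$. Thus for some $\rho$ and large $k$ we have $E_k(\cdot,\rho)<-11\pi$ on $B_\rho(z)$. By Lemma \ref{core}, $v_k$ is bounded above on $B_{\rho/2}(z)$. Elliptic estimates now give $w_k\to w$ in $C^2([-1,1]\times\Sp)$.

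The limit solves $\Delta_\theta w+e^w=2$. So the metric $\frac12e^wg_\Sp$ has curvature $1$, and it is the pull-back of $g_\Sp$ by a M\"obius map (cf.\ \cite{BV}):
\[
e^w=\frac{2(1-|b|^2)}{(1-b\cdot\theta)^2},\qquad b\in\R^3,\ |b|<1 .
\]
We have $\int\nabla_\theta w=2\int w\theta=\int e^w\theta$. Therefore \eqref{force} becomes
\[
0=\int_\Sp\Big(\frac12|\nabla_\theta w|^2+e^w\Big)\theta=2\int_\Sp\frac{1+b\cdot\theta}{1-b\cdot\theta}\,\theta .
\]
Taking the scalar product with $b$ gives $b=0$.
\end{proof}

In the rest of this section we assume that
\begin{equation}\label{H}
\begin{aligned}
&v\hbox{ solves \eqref{L} in }\overline{B_{2R}(y)},\quad y\hbox{ is a core point},\\
&E(z,R)\le\Lambda\ \hbox{ for all }z\in B_R(y).
\end{aligned}
\end{equation}
Constants may depend on $\Lambda$.

\begin{lemma}\label{hlow}
Under \eqref{H}, $h(y,r)\ge-C$ for $\ve(y)\le r\le R/8$.
\end{lemma}

\begin{proof}
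Let $z\in B_R(y)$ be any core point. By \eqref{E} and Lemma \ref{core},
\begin{equation}\label{diss}
4\pi\int_{\log\ve(z)}^{\log R}h_t^2\,dt\le\Lambda+11\pi .
\end{equation}
Recall that $m=4\pi(2-h_t)$ and that $rm$ is nondecreasing. Hence, for $r,r'\in[\ve(z),R/2]$,
\begin{equation}\label{three}
\begin{aligned}
&m(z,r)\le C,\qquad D(z,r)\le C-16\pi h(z,r),\\
&|h(z,r)-h(z,r')|\le C|\log(r/r')|^{1/2}.
\end{aligned}
\end{equation}

Suppose that $h(y,r)=-L$ with $L$ large. Then $r/\ve(y)$ is large, by \eqref{three} and Lemma \ref{core}(1). By \eqref{diss}, the inequality $m<4\pi$ cannot hold on a long interval of $t$. So we can decrease $r$ by a bounded factor, which changes $L$ by a bounded amount, and assume that $m(y,r)\ge4\pi$. After scaling, $y=0$ and $r=1$. Then \eqref{three} and the Poincar\'e inequality give
\begin{equation}\label{vL}
\int_{B_1}e^v\ge4\pi,\qquad \|v+L\|_{H^1(B_4)}^2\le CL .
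\end{equation}
We split $\int_{B_1}e^v$ according to the size of $v$.

Test \eqref{L} with $(v+L)^+$ times a cutoff function. This gives $\int_{B_1}(v+L)^+e^v\le CL$. So the set $\{v\ge NL\}$ contributes at most $\pi$, for a suitable $N=N(\Lambda)$. By the Sobolev inequality, $|\{v\ge-L/2\}\cap B_1|\le CL^{-3}$. So the set $\{v\le2\}$ contributes at most $CL^{-3}$.

Now let $j$ be an integer with $2\le j\le NL$, and let $\rho=2e^{-j/2}$. By Lemma \ref{core}(2), each point of $\{v\ge j\}\cap B_1$ is within $\rho$ of a core point $z\in B_2$ with $\ve(z)\le\rho/2$. Take a maximal $\rho$-separated family of these points. The balls $B=B_{2\rho}(z)$ cover $\{v\ge j\}\cap B_1$ with bounded overlap. By \eqref{vL} and the trace inequality, $h(z,1)=-L+O(\sqrt L)$. By \eqref{three}, also $h(z,2\rho)=-L+O(\sqrt L)$ and $D(z,2\rho)\le CL$. Thus the mean of $v$ on $\pa B$ is at most $j-L/2$, and the Sobolev--Poincar\'e inequality gives
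\[
|\{v\ge j\}\cap B|\le CL^{-6}\Big(\int_B|\nabla v|^2\Big)^3\le CL^{-4}\rho^2\int_B|\nabla v|^2 .
\]
Summing over the balls, $e^j|\{v\ge j\}\cap B_1|\le CL^{-3}$. Summing over $j$, the set $\{2\le v\le NL\}$ contributes at most $CL^{-2}$. For large $L$ these bounds contradict \eqref{vL}.
\end{proof}

\begin{theorem}\label{neck}
For each $\delta>0$ there is $K=K(\Lambda,\delta)$ such that, under \eqref{H},
\[
|v(y+x)-V(x)|\le\delta\quad\hbox{for }K\ve(y)\le|x|\le R/K .
\]
\end{theorem}

\begin{proof}
Regard $E(y,\cdot)$ as a function of $t\in I=[\log\ve(y),\log(R/8)]$. It is nondecreasing, with values in $[-11\pi,\Lambda]$. By Lemmas \ref{homog} and \ref{hlow} there is $\sigma(\delta)>0$ such that, if $[t-3,t+3]\subset I$,
\[
E(t+3)-E(t-3)\le\sigma(\delta)\quad\Longrightarrow\quad|w-\log2|+|\nabla w|\le\delta\ \hbox{ on }\{t\}\times\Sp .
\]
By \eqref{E} we can choose $\delta'$ so small that this conclusion, with $\delta'$ in place of $\delta$, implies $|E(t)-8\pi\log2|\le\sigma(\delta)/2$. We may assume that $I$ is long. Since $E$ is monotone and bounded, the hypothesis holds with $\sigma(\delta')$ at some points $t_0$ and $t_1$ within bounded distance of the two ends of $I$. Then $E(t_1)-E(t_0)\le\sigma(\delta)$, and the implication applies at every $t\in[t_0+3,t_1-3]$.
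\end{proof}

\section{Energy estimates and blow-up analysis}

\subsection{Energy estimates}

Let $(\la,u)$ solve \eqref{G}. Then $u>0$, and testing with the first eigenfunction gives $\la\le C$. The Pohozaev and energy identities read
\[
\frac12\int_{\pa\Om}(x\cdot\nu)(\pa_\nu u)^2+\frac12\int_\Om|\nabla u|^2=3\la\int_\Om(e^u-1),\qquad\int_\Om|\nabla u|^2=\la\int_\Om ue^u .
\]
Since $3e^u\le\frac14ue^u+C$, it follows that
\begin{equation}\label{glob}
\int_{\pa\Om}(\pa_\nu u)^2+\int_\Om|\nabla u|^2+\la\int_\Om e^u\le C .
\end{equation}
To exclude blow-up at the boundary we first show that small mass controls the energy.

\begin{lemma}\label{small}
There is an absolute constant $\eta>0$ with the following property. Let $u\ge0$ be smooth in $\overline{B_1}$, with $-\Delta u=f:=\la e^u$. If $0<\la\le\Lambda$, $\int_{B_1}u\le\Lambda$ and $\int_{B_1}f\le\eta$, then $\int_{B_{1/4}}|\nabla u|^2\le C(\Lambda)$.
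\end{lemma}

\begin{proof}
{\bf Step 1.} We claim that, if $m:=\int_{B_1}f\le1$, then with an absolute $C$,
\begin{equation}\label{onestep}
\int_{B_{1/2}}uf\le C\Big(1+\la+\int_{B_1}u\Big)+Cm\int_{B_1}uf .
\end{equation}
Extend $f$ by zero and write $u=P+H$, where $P=(4\pi|x|)^{-1}*f$. Then $H$ is harmonic in $B_1$ and $\|H\|_{C^1(B_{3/4})}\le C(1+\int u)$. Let $X$ be a Lipschitz vector field supported in $\overline{B_{3/4}}$. Since $\nabla f=f\nabla u$, symmetrization gives
\begin{equation}\label{sym}
\frac1{8\pi}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^3}f(x)f(y)=\int f(\operatorname{div}X+X\cdot\nabla H).
\end{equation}
Let $G$ be the set of $s\in[\frac12,\frac34]$ such that $\int_{||x|-s|<\rho}f\le C_1m\rho$ for all $\rho>0$. By the maximal inequality, $|G|\ge\frac18$ for an absolute $C_1$. Take $X=\chi(|x|)x$ with $\chi(r)=|G\cap(r,\infty)|/|G|$. Then
\[
(X(x)-X(y))\cdot(x-y)=\chi(|x|)|x-y|^2+(\chi(|x|)-\chi(|y|))\,y\cdot(x-y).
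\]
The last term is bounded by $8|x-y|^2$, and it vanishes if $|x-y|<\operatorname{dist}(|x|,G)$. For $\rho\ge\operatorname{dist}(|x|,G)$ we have $\int_{B_\rho(x)}f\le C\min\{m\rho,\rho^3Mf(x)\}$, where $M$ is the Hardy--Littlewood maximal operator. Summing over dyadic $\rho\le2$,
\[
\int_{|x-y|\ge\operatorname{dist}(|x|,G)}\frac{f(y)}{|x-y|}\,dy\le C+Cm\log^+Mf(x).
\]
So \eqref{sym} yields $\int_{B_{1/2}}fP\le C(1+\int u)+Cm\int f\log^+Mf$. Finally,
\[
f\log^+Mf\le2f\log^+f+(Mf)^{1/2}\log^+Mf .
\]
The last term has bounded integral over $B_1$ by the weak $(1,1)$ inequality, and $\log^+f\le u+\la$. This proves \eqref{onestep}.

{\bf Step 2.} Fix $s\in G$, and put $\delta=\delta(x)=s-|x|$ for $x\in B_s$. Then $\int_{B_{\delta/2}(x)}f\le2C_1\eta\delta$. Rescaling \eqref{onestep} to $B_{\delta/2}(x)$ gives
\[
\int_{B_{\delta/4}(x)}uf\le C(\Lambda)\delta^{-2}+C\eta\int_{B_{\delta/2}(x)}uf .
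\]
Let $Q=\sup_x\delta^2\int_{B_{\delta/4}(x)}uf$, which is finite. Cover $B_{\delta/2}(x)$ by a bounded number of balls $B_{\delta(y)/4}(y)$ with centres in it. We get $Q\le C(\Lambda)+C\eta Q$. For small $\eta$ this gives $\int_{B_{3/8}}uf\le C(\Lambda)$.

Let $P_1$ be the Newtonian potential of $f1_{B_{3/8}}$. Then $\int|\nabla P_1|^2\le\int_{B_{3/8}}fP\le C(\Lambda)$. The function $u-P_1$ is harmonic in $B_{3/8}$ and bounded in $L^1$. The lemma follows.
\end{proof}

Write $d(x)=\operatorname{dist}(x,\pa\Om)$.

\begin{lemma}\label{bdry}
There are $d_0>0$ and $C$ such that every solution of \eqref{G} satisfies $u\le C$ in $\{d<d_0\}$.
\end{lemma}

\begin{proof}
The Green function of $\Om$ is comparable to $|x-y|^{-1}\min\{1,d(x)d(y)|x-y|^{-2}\}$, see \cite{Zh}. Hence $g=-\pa_\nu u$ satisfies $g(z)\ge c\int d(y)|y-z|^{-3}e^{v(y)}dy$. Let $d=d(x)$ and $\Gamma_x=\pa\Om\cap B_{2d}(x)$. The upper bound for the Green function and \eqref{glob} give
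\begin{equation}\label{whit}
\fint_{B_{d/2}(x)}u+m(x,d/2)\le C\int_\Om\frac{d\,d(y)\,e^{v(y)}}{(|x-y|+d)^3}\,dy\le\frac Cd\int_{\Gamma_x}g\le C .
\end{equation}

We claim that there is no core point $y$ with $\ve(y)\le d(y)/2$ and $d(y)$ small. Suppose that $y_k$ are such points for solutions $u_k$, with $d_k=d(y_k)\to0$. Apply a rigid motion and a dilation by $1/d_k$, so that $y_k$ becomes $(0,0,1)$ and the domains tend to $\R^3_+$. The new functions solve $-\Delta\tilde u_k=\tilde f_k:=\la_kd_k^2e^{\tilde u_k}$. By \eqref{whit}, $\tilde u_k$ and $\tilde f_k$ are bounded in $L^1_{loc}(\R^3_+)$.

The $L^2$ norm of the normal derivative is invariant under the dilation. So, along a subsequence, the normal derivatives converge as measures to some $\tilde g\in L^2(\pa\R^3_+)$, and \eqref{whit} gives
\[
\limsup_{k\to\infty}\frac4{x_3}\int_{B_{x_3/4}(x)}\tilde f_k\le\frac C{x_3}\int_{\pa\R^3_+\cap B_{3x_3}(x)}|\tilde g| .
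\]
The functions $x_3^{-1}1_{\pa\R^3_+\cap B_{3x_3}(x)}$ tend weakly to $0$ in $L^2$ as $x$ leaves every compact subset of $\R^3_+$. So the right side is less than $\eta$ outside a compact set $K\subset\R^3_+$. By Lemma \ref{small}, $\nabla\tilde u_k$ is bounded in $L^2_{loc}(\R^3_+\setminus K)$.

Take $0\le\chi\in C_c^\infty(\R^3_+)$ equal to $1$ near $K\cup\overline{B_{1/2}((0,0,1))}$. Testing \eqref{stress} with $\chi x$,
\[
\int\chi\Big(\frac12|\nabla\tilde u_k|^2-3\tilde f_k\Big)\le C\int_{\operatorname{supp}\nabla\chi}\big(|\nabla\tilde u_k|^2+\tilde f_k\big)\le C .
\]
Hence $D(y_k,d_k/2)\le C$. By \eqref{whit} and superharmonicity, $h(y_k,d_k/2)\le C+2\log d_k$. So $E(y_k,d_k/2)\to-\infty$, which contradicts Lemma \ref{core}(1). This proves the claim.

Lemma \ref{core}(2) with $r=d(x)/2$ now gives $e^v\le16d^{-2}$ near $\pa\Om$. There $u(x)\le\fint_{B_{d/2}(x)}u+C\le C$, by \eqref{whit}.
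\end{proof}

\subsection{A Liouville theorem}

The next proof uses moving planes \cite{GNN}; see \cite{Zo} for a similar result for power nonlinearities.

\begin{lemma}\label{liou}
Let $W$ solve \eqref{L} in $\R^3$, with $W\le W(0)=0$ and $W-V\to0$ at infinity. Then $W=U$.
\end{lemma}

\begin{proof}
{\bf Step 1: decay.} Let $\phi(t,\theta)=(W-V)(e^t\theta)$ and $n(t)=\sup_{[t,\infty)\times\Sp}|\phi|$. Expanding \eqref{force} and using $\int\nabla_\theta\phi=2\int\phi\theta$, we find
\begin{equation}\label{linforce}
\Big|\int_\Sp(\phi_t+\phi)\theta\Big|\le C\int_\Sp(\phi^2+|\nabla\phi|^2)
\end{equation}
for large $t$. Consider a solution $\psi$ of $L_0\psi=0$ on $\{t>0\}$ with $|\psi|\le1$ and $\int(\psi_t+\psi)\theta=0$. The last condition removes the root $0$ in \eqref{roots}. So $|\psi|\le C_1e^{-t/2}$ with an absolute $C_1$.

Fix $T$ with $C_1e^{-T/2}<e^{-2T/5}$. We claim that $n(t+T)\le e^{-2T/5}n(t)$ for large $t$. Otherwise there are $t_k\to\infty$ and $s_k\ge t_k$ with $\max_\theta|\phi(s_k+T,\theta)|>e^{-2T/5}n(t_k)$. By elliptic estimates and \eqref{linforce}, a subsequence of $\phi(s_k+\cdot\,,\cdot)/n(t_k)$ converges locally in $C^1$ to a function $\psi$ as above. This contradicts the choice of $T$. Therefore
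\begin{equation}\label{dec}
|W-V|+|x||\nabla(W-V)|\le C|x|^{-2/5}\quad\hbox{for }|x|\ge1 .
\end{equation}

{\bf Step 2: symmetry.} On $\{x_1>s\}$ put
\[
w_s(x)=W(2s-x_1,x_2,x_3)-W(x),\quad\rho=|x-(s,0,0)|,\quad g_s=(x_1-s)\rho^{-5/4}.
\]
Then $-\Delta g_s=\frac{35}{16}\rho^{-2}g_s$, and $-\Delta w_s\ge e^Ww_s$ by convexity. The quotient $w_s/g_s$ extends continuously in $(s,x)$ to $\{x_1\ge s\}$, and vanishes where $\rho=0$. By \eqref{dec} it tends to $0$ as $|x|\to\infty$.

Suppose that $w_s$ is negative somewhere. Then $w_s/g_s$ has a minimum $-c<0$ at some point $x_s$, and
\[
w_s+cg_s\ge0,\qquad-\Delta(w_s+cg_s)\ge c\Big(\frac{35}{16}\rho^{-2}-e^W\Big)g_s .
\]
By the strong maximum principle, or by the Hopf lemma if $x_s$ lies on the plane, $\rho^2e^W\ge\frac{35}{16}$ at $x_s$. Recall that $|x|^2e^W\to2$. For large positive $s$ we have $\rho\le|x|$, so there is no such point. For bounded $s$, the points $x_s$ stay bounded and satisfy $\rho\ge1$.

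Let $s_0$ be the least number such that $w_s\ge0$ for all $s\ge s_0$. It is finite because $W\to-\infty$. If $w_{s_0}\not\equiv0$, then $w_{s_0}/g_{s_0}>0$ wherever $\rho>0$, again by the strong maximum principle and the Hopf lemma. This fails at a limit of points $x_s$ with $s\uparrow s_0$. So $W$ is symmetric about $\{x_1=s_0\}$. As $W$ is not periodic, $w_s\not\equiv0$ for $s>s_0$, and thus $\pa_1W<0$ on $\{x_1>s_0\}$. Since $\nabla W(0)=0$, we get $s_0=0$. The direction was arbitrary, so $W$ is radial.
\end{proof}

\subsection{Blow-up analysis}

\begin{theorem}\label{blow}
There is $r_0=r_0(\Om)>0$ with the following property. Let $(\la_k,u_k)$ solve \eqref{G}, with $\max u_k\to\infty$. After passing to a subsequence, there are $n\ge1$ points $c_1,\dots,c_n\in\Om$, at distance at least $r_0$ from each other and from $\pa\Om$, such that:
\begin{itemize}
\item[(1)] $\mu_k\to\mu_*\in\R$, and $v_k\to v_*$ in $C^3_{loc}(\overline\Om\setminus\{c_1,\dots,c_n\})$;
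\item[(2)] if $a_{k,i}$ is a maximum point of $v_k$ on $\overline{B_{r_0/2}(c_i)}$ and $\ve_{k,i}=\ve(a_{k,i})$, then $a_{k,i}\to c_i$, $\ve_{k,i}\to0$ and
\begin{equation}\label{fine}
|v_k(a_{k,i}+x)-U_{\ve_{k,i}}(x)|\le C|x|^{5/4}\quad\hbox{for }|x|\le r_0 .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
{\bf Step 1.} We have $\max v_k\to\infty$, since otherwise $\Delta u_k$ and $u_k$ would be bounded along a subsequence. Let $R=d_0/4$. By \eqref{glob}, $E_k(z,R)\le C+8\pi\mu_k$ whenever $d(z)\ge2R$. By Lemma \ref{bdry}, for large $k$ a global maximum point of $v_k$ has $d\ge d_0$ and is a core point. Lemma \ref{core}(1) then shows that $\mu_k$ is bounded below.

Thus \eqref{H} holds with a fixed $\Lambda$ at every core point with $d\ge d_0$. Put $r_0=R/K(\Lambda,1)$, where we take $K\geq1$. Suppose that $v_k(x_k)\to\infty$ and $x_k\to c$ along a subsequence. By Lemma \ref{core}(2) there are core points $y_k\to c$ with $\ve(y_k)\to0$. By Theorem \ref{neck}, this subsequence is locally bounded in $B_{r_0}(c)\setminus\{c\}$. After finitely many such extractions we obtain the points $c_i$, and $v_k$ is locally bounded elsewhere in $\overline\Om$. This gives (1), and also $a_{k,i}\to c_i$ and $\ve_{k,i}\to0$.

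{\bf Step 2.} Drop the index $i$. For large $k$, $a_k$ is a core point. By the Harnack inequality, Theorem \ref{neck} and Lemma \ref{liou}, the functions $v_k(a_k+\ve_kx)+2\log\ve_k$ converge locally uniformly to $U$. Let $f_k=v_k(a_k+\cdot)-U_{\ve_k}$. Using Theorem \ref{neck} again, we see that $f_k$ is bounded on $B_{r_0}$, and that $\sup_{B_{r_k}}|f_k|\to0$ whenever $r_k\to0$. Moreover
\begin{equation}\label{feq}
\Delta f_k+e^{U_{\ve_k}}(e^{f_k}-1)=0,\qquad f_k(0)=0,\quad\nabla f_k(0)=0 .
\end{equation}

Suppose that $N_k=\max_{0<|x|\le r_0}|x|^{-5/4}|f_k|\to\infty$ along a subsequence. The maximum is attained at a radius $r_k\to0$. A subsequence of $f_k(r_kx)/(N_kr_k^{5/4})$ converges to a function $f\not\equiv0$ with
\[
|f|\le|x|^{5/4},\qquad\Delta f+Qf=0\ \hbox{ in }\R^3\setminus\{0\}.
\]
Here $Q=0$, $e^V$ or $e^{U_\ve}$, according as $\ve_k/r_k$ tends to $\infty$, to $0$ or to some $\ve\in(0,\infty)$. Expand $f$ in spherical harmonics. In the first two cases all coefficients vanish, since no indicial root has real part $\frac54$.

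In the third case $f$ is smooth at $0$. The coefficients of degrees $0$ and $1$ vanish because $f=o(|x|)$. A coefficient $f_\ell$ of degree $\ell\ge2$ is $O(r^{-5/2})$ at infinity, by \eqref{roots} and $r^2e^{U_\ve}=2+O(r^{-1/2})$. The positive function $-U_\ve'$ solves the equation of degree $1$, and $f_\ell/U_\ve'$ tends to $0$ both at $0$ and at $\infty$. By the maximum principle $f_\ell=0$. So $f\equiv0$ in all cases, a contradiction.
\end{proof}

\section{The energy near a singular solution}

We call a set or a function \emph{definable} if it is globally subanalytic. We use the following standard facts, see \cite{vdD,DM}.
\begin{itemize}
\item Definable sets include the semialgebraic and the compact semianalytic sets. They are stable under Boolean operations and projections. They admit definable choice functions and $C^1$ cell decompositions.
\item A definable function of $\sigma\in(0,\sigma_0)$ has a convergent Puiseux expansion at $0$. So it either vanishes near $0$, or equals $c\sigma^b(1+o(1))$ with $c\ne0$ and $b\in\mathbb Q$. We call $b$ its \emph{order}. The expansion may be differentiated term by term.
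\end{itemize}
An \emph{arc} is a definable map on an interval $(0,\sigma_0)$. Statements about arcs are meant for small $\sigma$. We say that a set $\Pi\subset\R^3\times[0,\infty)$, with coordinates $(\mu,S,p,q)$, is \emph{transverse} if it is compact and definable, and if every arc in $\Pi$ with $q\to0$ satisfies
\begin{equation}\label{T}
q'\le S'-p\mu'\le2q' .
\end{equation}
Finite unions and compact definable subsets of transverse sets are transverse.

\begin{theorem}\label{red}
Let $v_*$ be a limit as in Theorem \ref{blow}. There is a transverse set $\Pi$ with the following property. For every $q_0>0$, each solution $v$ that is sufficiently close to $v_*$ in $L^1(\Om)$ satisfies
\[
(\mu,S(v),p(v),q)\in\Pi\quad\hbox{for some }q\in(0,q_0].
\]
\end{theorem}

The proof occupies this section. Given a solution $v$, choose a maximum point $a_i$ of $v$ on $\overline{B_{r_0/2}(c_i)}$, and put
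\[
\ve_i=\ve(a_i),\qquad\zeta_i=A\ve_i^{-\gamma},\qquad\zeta=(\zeta_1,\dots,\zeta_n)\in\C^n\setminus\{0\}.
\]
We regard $\C^n$ as a real vector space. Limits and $O(\cdot)$ refer to $v\to v_*$ in $L^1$. Since $v_*$ is unbounded exactly at the $c_i$, every such sequence has a subsequence to which Theorem \ref{blow} applies with the same points. A bound that holds along a subsequence of every sequence holds with a uniform constant near $v_*$.

\subsection{The setting}

Let $\rho<r_0/4$ be small; it is fixed in \eqref{rho} below. Put $B=\bigcup_iB_\rho(c_i)$. Near $c_i$ we write $r=|x-c_i|$, and we centre $V$, $L_0$ and $\varphi_{\ve_i}$ at $c_i$. Let $0\le\chi\le1$ be a smooth radial function, supported in $B_\rho(0)$ and equal to $1$ on $B_{\rho/2}(0)$. Set $\chi_i(x)=\chi(x-c_i)$, $\tilde\chi_i(x)=\chi((x-c_i)/2)$ and
\[
\Phi_a(x)=x+\sum_i\tilde\chi_i(x)(a_i-c_i),\qquad V_\mu=\mu+\sum_i\tilde\chi_i(V-\mu).
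\]
For $a$ near $c=(c_1,\dots,c_n)$, $\Phi_a$ is a diffeomorphism of $\overline\Om$ and a translation on each $B_\rho(c_i)$.

Let $X_\tau$ be the space of functions on $\overline\Om\setminus\{c_i\}$ that vanish on $\pa\Om$ and have finite norm
\[
\|f\|_{C^{2,1/2}(\overline\Om\setminus B)}+\sup_{i,\ 0<s\le\rho}s^{-\tau}\|f(c_i+s\,\cdot)\|_{C^{2,1/2}(B_2\setminus B_{1/2})} .
\]
Define $Y_\tau$ in the same way, with $C^{0,1/2}$, the factor $s^{2-\tau}$, and no boundary condition. We use $\tau\in\{\frac14,\frac34,\frac54\}$. For $\xi=(f,a,\mu)$ put $v_\xi=(V_\mu+f)\circ\Phi_a^{-1}$ and
\[
\mathcal F(\xi)=(\Delta v_\xi+e^{v_\xi})\circ\Phi_a .
\]
On $B$ we have $\mathcal F=\Delta f+e^V(e^f-1)$. So $\mathcal F$ is a real-analytic map with values in $Y_\tau$, for $f\in X_\tau$. It vanishes at $\xi_*=(f_*,c,\mu_*)$, where $f_*=v_*-V_{\mu_*}$.

For a solution $v$, define $\varphi$, $\psi$ and $f$ by
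\[
\varphi=\sum_i\chi_i\varphi_{\ve_i},\qquad\psi=\psi_\zeta=\sum_i\chi_i\re(\zeta_ir^\gamma),\qquad v\circ\Phi_a=V_\mu+f+\varphi .
\]
By \eqref{fine}, \eqref{feq} and Schauder estimates on dyadic annuli, $f$ is bounded in $X_{5/4}$. Hence $f_*\in X_{5/4}$, and $f\to f_*$ in $X_{3/4}$. By \eqref{prof} there is an absolute $C_0\ge1$ such that, for small $\zeta$,
\begin{equation}\label{C0}
|\varphi-\psi|+|e^\varphi-1-\psi|\le C_0|\zeta|^2r^{-1}\quad\hbox{on }B .
\end{equation}
The functional $\omega(f)=\int_Br^{-1}(|\Delta f|+e^V|e^f-1|)$ is continuous on $X_{1/4}$. On $B$ we have $f_*=v_*-V$, so $\omega(f_*)=O(\rho^{5/4})$. We fix $\rho$ so that
\begin{equation}\label{rho}
C_0\,\omega(f_*)\le\tfrac12 .
\end{equation}

The equation for $v$ says that $\mathcal F(\xi)=0$ outside $B$, and that on $B$
\[
\mathcal F(\xi)+\big[\Delta\varphi+e^V(e^\varphi-1)\big]+e^V(e^f-1)(e^\varphi-1)=0 .
\]
The bracket and $L_0\psi$ are both supported in $\{\rho/2\le r\le\rho\}$, and they differ by $O(|\zeta|^2)$. Define
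\[
\mathcal G(f)\zeta=L_0\psi_\zeta+e^V(e^f-1)\psi_\zeta .
\]
This is linear in $\zeta$, and analytic in $f$ as a map $X_\tau\to Y_{\tau-1/2}$ for $\tau=\frac34,\frac54$. From \eqref{prof} we obtain
\begin{equation}\label{res}
\|\mathcal F(\xi)\|_{Y_{3/4}}=O(|\zeta|),\qquad\|\mathcal F(\xi)+\mathcal G(f)\zeta\|_{Y_{1/4}}=O(|\zeta|^2).
\end{equation}

\subsection{The finite-dimensional approximation}

\begin{lemma}\label{LS}
There are a finite-dimensional space $N$ and a real-analytic map $\hat f(k,a,\mu,\zeta)\in X_{1/4}$, defined for $k\in N$ and $(k,a,\mu,\zeta)$ near $(0,c,\mu_*,0)$, with the following property. For each solution $v$ near $v_*$ there is $k\in N$, with $k\to0$, such that
\[
\|f-\hat f(k,a,\mu,\zeta)\|_{X_{1/4}}=O(|\zeta|^2).
\]
\end{lemma}

\begin{proof}
The operator $L=D_f\mathcal F(\xi_*)=\Delta+e^{v_*}$ has the indicial roots \eqref{roots} at each $c_i$. None of them has real part in $[\frac14,\frac54]$. By the theory of elliptic operators with conical points \cite{MP,LM}, $L:X_\tau\to Y_\tau$ is Fredholm for $\tau$ in this interval, with constant index. Moreover $f\in X_{1/4}$ and $Lf\in Y_\tau$ imply $f\in X_\tau$.

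So the kernel $N$ does not depend on $\tau$, and a complement $N'$ of the range in $Y_{5/4}$ is a complement of the range in each $Y_\tau$. Let $P:X_{1/4}\to N$ be a bounded projection. Let $T$ be zero on $N'$ and the inverse of $L|_{\ker P}$ on the range. Then $T:Y_\tau\to X_\tau$ is bounded and $TL=I-P$.

Put $\mathcal H(f,a,\mu)=T\mathcal F(f,a,\mu)+P(f-f_*)$, so that $D_f\mathcal H(\xi_*)=I$. By the analytic implicit function theorem, the equation $\mathcal H(f_0,a,\mu)=k$ defines an analytic map $f_0(k,a,\mu)\in X_{5/4}$ near $f_*$. Set
\[
\hat f=f_0-D_f\mathcal H(f_0,a,\mu)^{-1}T\mathcal G(f_0)\zeta .
\]
For a solution take $k=P(f-f_*)$. Then $\mathcal H(f,a,\mu)-\mathcal H(f_0,a,\mu)=T\mathcal F(\xi)$. Both $f$ and $f_0$ tend to $f_*$ in $X_{3/4}$, so the first bound in \eqref{res} gives $\|f-f_0\|_{X_{3/4}}=O(|\zeta|)$. Consequently $\|(\mathcal G(f)-\mathcal G(f_0))\zeta\|_{Y_{1/4}}=O(|\zeta|^2)$. The second bound in \eqref{res} and Taylor's formula now give
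\[
D_f\mathcal H(f_0,a,\mu)(f-f_0)=-T\mathcal G(f_0)\zeta+O(|\zeta|^2)\quad\hbox{in }X_{1/4}.\qedhere
\]
\end{proof}

\subsection{The calculation of the energy}

For $f\in X_{1/4}$ define the real-analytic functional
\[
\mathcal K(\xi,\zeta)=S(v_\xi)+\int_B\mathcal F(\xi)\psi_\zeta+\frac12\int_B\psi_\zeta L_0\psi_\zeta .
\]

\begin{lemma}\label{exp}
At the point $(\xi,\zeta)$ associated with a solution $v$,
\begin{gather}
\Big|S(v)-\mathcal K-\frac{7\pi}2|\zeta|^2\Big|\le\Big(\frac12+o(1)\Big)|\zeta|^2,\label{K1}\\
\|D_f\mathcal K\|_{X_{1/4}^*}+|\pa_a\mathcal K|+|\pa_\mu\mathcal K-p(v)|=O(|\zeta|^2),\label{K2}\\
|\pa_\zeta\mathcal K|=O(|\zeta|),\qquad|\zeta\cdot\pa_\zeta\mathcal K|\le\Big(\frac12+o(1)\Big)|\zeta|^2.\label{K3}
\end{gather}
\end{lemma}

\begin{proof}
Keep $\varphi$ fixed and let $\xi$ be arbitrary for the moment. Since $\int\nabla V\cdot\nabla\varphi=\int e^V\varphi$,
\begin{equation}\label{split}
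S\big((V_\mu+f+\varphi)\circ\Phi_a^{-1}\big)=S(v_\xi)+\int_B\mathcal F(\xi)\psi+\mathcal R(f)+I,
\end{equation}
where
\begin{align*}
\mathcal R(f)&=\int_B\big[(\varphi-\psi)\Delta f+e^V(e^f-1)(e^\varphi-1-\psi)\big],\\
I&=\int_B\Big[e^V(e^\varphi-1-\varphi)-\frac12|\nabla\varphi|^2\Big].
\end{align*}
By \eqref{C0}, $|\mathcal R(f)|\le C_0\omega(f)|\zeta|^2$ and $\|D\mathcal R(f)\|_{X_{1/4}^*}=O(|\zeta|^2)$.

We compute $I$ on one ball. Let $G(\varphi)=2(e^\varphi-1-\varphi)$. For $r\le\rho/2$, equation \eqref{ode} gives
\[
\frac d{dt}\Big[e^t\Big(\frac12\varphi_t^2+G(\varphi)\Big)\Big]=e^t\Big(G(\varphi)-\frac12\varphi_t^2\Big).
\]
So the region $r<\rho/2$ contributes
\[
4\pi r\Big(\frac12\varphi_t^2+G(\varphi)\Big)\Big|_{r=\rho/2}=2\pi r(\psi_t^2+2\psi^2)\big|_{r=\rho/2}+O(|\zeta|^3).
\]
Up to $O(|\zeta|^3)$, the region $\rho/2<r<\rho$ contributes
\[
\frac12\int(e^V\psi^2-|\nabla\psi|^2)=\frac12\int\psi L_0\psi+2\pi r\psi\psi_t\big|_{r=\rho/2}.
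\]
For $\psi=\re(\zeta_ir^\gamma)$ we have
\[
r(\psi_t^2+\psi\psi_t+2\psi^2)=r\Big[\Big(\psi_t+\frac\psi2\Big)^2+\frac74\psi^2\Big]=\frac74|\zeta_i|^2 .
\]
Hence $I=\frac12\int_B\psi L_0\psi+\frac{7\pi}2|\zeta|^2+O(|\zeta|^3)$. With \eqref{rho}, this proves \eqref{K1}.

Since $v$ is a smooth solution, the left side of \eqref{split} has derivative $0$ in $f$ and in $a$, and derivative $p(v)$ in $\mu$. As $I$ does not depend on $\xi$, this proves \eqref{K2}.

The first bound in \eqref{K3} follows from \eqref{res}. Again by \eqref{res},
\[
\zeta\cdot\pa_\zeta\mathcal K=\int_B(\mathcal F(\xi)+L_0\psi)\psi=-\int_Be^V(e^f-1)\psi^2+O(|\zeta|^3).
\]
Since $\psi^2\le|\zeta|^2/r$, the last integral is bounded by $\omega(f)|\zeta|^2$.
\end{proof}

\subsection{The proof of Theorem \ref{red}}

Let $z=(k,a)$ and
\[
\kappa(z,\mu,\zeta)=\mathcal K\big((\hat f(k,a,\mu,\zeta),a,\mu),\zeta\big).
\]
This function of finitely many variables is analytic near a small closed ball $\mathcal B$ centred at $(0,c,\mu_*,0)$. By Lemma \ref{LS}, replacing $f$ by $\hat f$ changes the first derivatives of $\mathcal K$ by $O(|\zeta|^2)$. By \eqref{K2}, it changes the value of $\mathcal K$ by $O(|\zeta|^4)$. So Lemma \ref{exp} and the chain rule show that, for a fixed $C$, the data of every solution near $v_*$ satisfy
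\begin{equation}\label{M}
\begin{aligned}
&\Big|S-\kappa-\frac{7\pi}2|\zeta|^2\Big|\le|\zeta|^2,&\qquad&|\pa_z\kappa|+|\pa_\mu\kappa-p|\le C|\zeta|^2,\\
&|\pa_\zeta\kappa|\le C|\zeta|,&&|\zeta\cdot\pa_\zeta\kappa|\le|\zeta|^2 .
\end{aligned}
\end{equation}
Let $\mathcal M$ be the set of all $(z,\mu,\zeta,S,p)\in\mathcal B\times\R^2$ that satisfy \eqref{M}. Let $\Pi$ be its image under the map to $(\mu,S,p,q)$ with $q=9|\zeta|^2$. Both sets are compact and definable. For solutions we have $0<|\zeta|\to0$, so it only remains to check \eqref{T}.

Lift an arc in $\Pi$ with $q\to0$ to an arc in $\mathcal M$. If $\zeta\equiv0$, then \eqref{M} gives $S=\kappa$ and $\kappa'=p\mu'$, so \eqref{T} holds. Otherwise $|\zeta|$ has some order $b>0$. Put $\nu=|\zeta|^2$. The Puiseux expansions give
\[
\zeta'=\frac b\sigma\zeta+o\Big(\frac{|\zeta|}\sigma\Big),\qquad\nu'=(2b+o(1))\frac\nu\sigma,\qquad|z'|+|\mu'|=o\Big(\frac1\sigma\Big).
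\]
By \eqref{M} and the chain rule, $|\kappa'-p\mu'|\le(\frac12+o(1))\nu'$. The definable function $S-\kappa-\frac{7\pi}2\nu$ is bounded by $\nu$, so its derivative is bounded by $(1+o(1))\nu'$. Therefore
\[
\Big|S'-p\mu'-\frac{7\pi}2\nu'\Big|\le\Big(\frac32+o(1)\Big)\nu' .
\]
This gives $9\nu'\le S'-p\mu'\le13\nu'$, and hence \eqref{T}. \hfill$\Box$

\section{Transverse sets contain no integral graph}

We use the preparation theorem \cite{Par,LR} in two variables. It says that the domain of a definable function $q(\mu,S)\ge0$ has a finite definable partition such that, on each piece, either $q\equiv0$ or $q\asymp A(\mu)|S-S_0(\mu)|^\beta$. Here $A>0$ and $S_0$ are definable, $\beta\in\mathbb Q$, and $\asymp$ means that the ratio lies between two positive constants.

\begin{lemma}\label{tame}
Let $\Pi\subset\{\mu\ge0\}$ be transverse, with $q=0$ on $\Pi\cap\{\mu=0\}$. Then there is no Lipschitz function $j$ on an interval $(0,\mu_0)$ with the following property: at each $\mu$ both one-sided derivatives $j'_\pm(\mu)$ exist, and $(\mu,j(\mu),j'_\pm(\mu),q_\pm)\in\Pi$ for some $q_\pm>0$.
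\end{lemma}

\begin{proof}
Suppose that $j$ exists. All statements below are for small $\mu>0$. The maximum of $q$ over the slice of $\Pi$ at $\mu$ is definable, and it tends to $0$ by compactness. So
\begin{equation}\label{delta}
q\le\mu^\delta\ \hbox{ on }\Pi,\quad\hbox{for some }\delta>0 .
\end{equation}

{\bf Step 1: $j$ does not meet any definable function $S(\mu)$ near $0$.} Consider the set of $\mu$ for which $\Pi$ contains a point $(\mu,S(\mu),p,q)$ with $q>0$ and $p\ge S'(\mu)$. It is definable. If it accumulated at $0$, definable choice would give an arc with $q'>0$ and $S'-p\le0$, against \eqref{T}. So at every small zero of $j-S$ both one-sided derivatives of $j-S$ are negative. There is at most one such zero.

By a \emph{band} we mean a set $\{S_-(\mu)<S<S_+(\mu)\}$ with $S_\pm$ definable, contained in the projection of $\Pi$ to the $(\mu,S)$-plane. By Step 1 and cell decomposition, given any finite definable partition of the plane, the graph of $j$ lies in a band contained in one piece.

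Over each point of the projection choose definably a point of $\Pi$ with maximal $p$. Denote its last two coordinates by $p(\mu,S)$ and $q(\mu,S)$. Then
\begin{equation}\label{sub}
j'\le p(\mu,j)\quad\hbox{a.e.}
\end{equation}
For every definable function $S(\mu)$ with graph in a band, \eqref{T} gives
\begin{equation}\label{star}
Q'\le S'-p(\mu,S)\le2Q',\qquad Q(\mu):=q(\mu,S(\mu)).
\end{equation}

{\bf Step 2: if $q\le C\mu^a$ on a band, with $a>0$ rational, then its width is $O(\mu^a)$.} Suppose that $W=S_+-S_-$ has order $b<a$. For $0<\tau<1$ put
\[
G(\mu,\tau)=\frac{p(\mu,S_-+\tau W)-S_-'-\tau W'}W .
\]
By \eqref{star}, every definable $\tau(\mu)\in(0,1)$ satisfies $\tau'-G(\mu,\tau)=O(\mu^{a-b-1})$. By cell decomposition there is an interval $[\tau_1,\tau_2]\subset(0,1)$ on which $G(\mu,\cdot)$ is monotone for all small $\mu$. The constant functions $\tau_1$ and $\tau_2$ show that $G=O(\mu^{a-b-1})$ uniformly on this interval. Then $\tau=\tau_1+\mu^{(a-b)/2}$ gives a contradiction.

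In particular, $q$ does not vanish identically on any band.

{\bf Step 3: $q\asymp\mu^a$ cannot hold on a band containing the graph of $j$.} Suppose it does. Then $a\ge\delta$, and the width is $O(\mu^a)$ by Step 2. For each definable $S$ in the band,
\[
(S-S_-)'=\frac a\mu(S-S_-)+o(\mu^{a-1}),\qquad Q'\ge2c\mu^{a-1},
\]
with $c>0$ independent of $S$. By \eqref{star},
\[
p(\mu,S)\le S_-'+\frac a\mu(S-S_-)-c\mu^{a-1}
\]
along each such $S$. By definable choice this holds on the whole band for small $\mu$. Now \eqref{sub} gives $\big(\mu^{-a}(j-S_-)\big)'\le-c/\mu$. This is impossible, because $\mu^{-a}(j-S_-)$ is bounded.

{\bf Step 4: reduction to a sector.} By the preparation theorem, the graph of $j$ lies in a band on which $q\asymp\mu^\alpha|S-S_0|^\beta$ and $S-S_0$ has a constant sign $\varsigma=\pm1$. Subtract $S_0$ from $S$ and $j$, and $S_0'$ from $p$. This preserves \eqref{sub} and \eqref{star}, so we may assume that $S_0=0$.

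By Step 1, $|j|/\mu^b$ has a limit in $[0,\infty]$ for each rational $b$. By Step 3, this limit is $0$ or $\infty$, and also $\beta\ne0$. Write the band as $\{S_1<\varsigma S<S_2\}$ with $S_1\ge0$. Then
\begin{equation}\label{wide}
S_1=o(|j|),\qquad|j|=o(S_2),
\end{equation}
and the orders of $S_1,S_2$ satisfy $b_2<b_1\le\infty$.

For rational $b\in(b_2,b_1)$, Step 2 applied to $\{\mu^b<\varsigma S<2\mu^b\}$ gives $\alpha+b\beta\le b$. This inequality extends to $b_2$, and to $b_1$ if $b_1$ is finite. If $b_1=\infty$ it implies $\beta\le1$. Since $\mu^\alpha|S|^{\beta-1}$ is monotone in $|S|$, we conclude that
\begin{equation}\label{qS}
q\ge c|S|\quad\hbox{on the band}.
\end{equation}
By Step 1, the limit $b_*=\lim_{\mu\to0}\log|j|/\log\mu\in(-\infty,\infty]$ exists.

{\bf Step 5: the case $b_*<\infty$.} Shrink the band so that $g=\mu p/S$ is monotone in $S$. Properties \eqref{wide} and \eqref{qS} persist. If $S$ is definable, of order $b$ and in the band, then \eqref{star}, \eqref{delta} and \eqref{qS} give
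\[
\varsigma\big(b-g(\mu,S)\big)\ge\frac{\mu Q'}{|S|}-o(1)\ge c\delta-o(1).
\]
Take rationals $b'<b_*<b''$ close to $b_*$. The functions $\varsigma\min\{S_2/2,\mu^{b'}\}$ and $\varsigma\max\{2S_1,\mu^{b''}\}$ lie in the band, on opposite sides of $j$, and have orders in $[b',b'']$. By the monotonicity of $g$, $\varsigma(b_*-g(\mu,j))\ge c\delta/2$. Then \eqref{sub} gives
\[
\varsigma\mu(\log|j|)'\le\varsigma g(\mu,j)\le\varsigma b_*-c\delta/2 .
\]
Integrating, we get $\varsigma b_*\le\varsigma b_*-c\delta/2$, a contradiction.

{\bf Step 6: the case $b_*=\infty$.} Now $S_1=0$. Let $F$ be a definable function on the band and $\tilde F=F/(1+|F|)$. The limit $F_0(\mu)=\lim_{S\to0}\tilde F(\mu,S)$ exists and is definable. Moreover $|\tilde F-F_0|\le\mu$ whenever $|S|$ is less than some positive definable function of $\mu$. So $F$ converges in $[-\infty,\infty]$ as $\mu\to0$, uniformly on $\{0<\varsigma S<\mu^{b_0}\}$ for some $b_0$. This region contains the graph of $j$.

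Let $x$ and $y$ be the limits of $S/q$ and $\mu p/q$ in this sense. By \eqref{qS}, $x$ is finite. Apply \eqref{star} to $S=\varsigma\mu^b$ with $b>b_0$ rational, and multiply by $\mu/Q$. This yields
\[
\alpha+b\beta\le bx-y\le2(\alpha+b\beta).
\]
Hence $y$ is finite, and letting $b\to\infty$ gives $\beta\le x\le2\beta$. Since $\beta\ne0$, it follows that $x>0$. So $j>0$, and $j'\le p(\mu,j)\le Cj/\mu$. This implies $j\ge c\mu^C$, which contradicts $b_*=\infty$.
\end{proof}

\section{Infinitely many turning points}

\subsection{The proof of Theorem \ref{th1}}

Suppose that $\mu(s)$ is monotone for large $s$. By Theorem \ref{blow} it has a finite limit $\mu_*$. Differentiating \eqref{Sp} in a local $C^1$ parameter and using \eqref{G}, we obtain
\begin{equation}\label{leg}
S(v(s_2))-S(v(s_1))=\int_{s_1}^{s_2}p(v(s))\,d\mu(s).
\end{equation}
The function $p(v(s))$ is continuous, and it is bounded by \eqref{glob}. As $\mu$ is monotone, $S(v(s))$ has a limit $S_*$, and $|S-S_*|\le C|\mu-\mu_*|$ along the curve.

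By \eqref{glob}, the set $\mathcal W$ of $L^1$-limit points of $v(s)$ as $s\to\infty$ is compact, and $v(s)$ approaches it. For $v_*\in\mathcal W$ take the set $\Pi$ of Theorem \ref{red}. By \eqref{T}, it contains no arc with $\mu\equiv\mu_*$, $S\equiv S_*$ and $0<q\to0$. So there is $q_0>0$ such that $\Pi$ has no point with $\mu=\mu_*$, $S=S_*$ and $0<q\le q_0$. The set
\[
\Pi(v_*)=\Pi\cap\{|S-S_*|\le C|\mu-\mu_*|,\ q\le q_0\}
\]
is transverse, and $q=0$ on its slice $\{\mu=\mu_*\}$. By Theorem \ref{red}, it contains the data of $v(s)$, with some $q>0$, whenever $s$ is large and $v(s)$ lies in a certain neighbourhood of $v_*$.

Finitely many of these neighbourhoods cover $\mathcal W$. Let $\Pi_0$ be the union of the corresponding sets $\Pi(v_*)$. For all large $s$ it contains a point $(\mu(s),S(v(s)),p(v(s)),q)$ with $q>0$. In particular $\mu(s)\ne\mu_*$.

The substitution $(\mu,p)\mapsto\pm(\mu-\mu_*,p)$ preserves \eqref{T} and \eqref{leg}. So we may assume that $\mu(s)\downarrow0$, and we intersect $\Pi_0$ with $\{\mu\ge0\}$. By \eqref{leg}, $S(v(s))=j(\mu(s))$ for a Lipschitz function $j$. Its one-sided derivatives at $\mu$ are the values of $p$ at the two ends of the compact interval $\{s:\mu(s)=\mu\}$. This contradicts Lemma \ref{tame}. \hfill$\Box$

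\subsection{The proof of Theorem \ref{th2}}

On the principal branch, $\la$ is analytic in a local parameter near each point, and it is not constant near $s=0$. By the identity theorem it is not constant on any interval. So its local extrema are strict and have no finite accumulation point. If there were only finitely many, $\la$ would be monotone for large $s$. This contradicts Theorem \ref{th1}. \hfill$\Box$

\end{document}
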